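\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conj}{Conjecture}[section]
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\cG{{\mathcal G}}
\def\cC{{\mathcal C}}
\def\coex{{\rm Coex}}
\def\Cox{\hfill$\Box$}
\def\eps{\varepsilon}
\begin{document}

\title{Coexistence regions for the two-type \\ Richardson model in stationary media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Two infections compete for the sites of $\Z^d$, crossing an edge $e$ at rates $r(e)$ and $\lambda r(e)$. For $r\equiv1$, H\"aggstr\"om and Pemantle conjectured that both can grow forever only if $\lambda=1$. We consider stationary ergodic rates bounded away from $0$ and $\infty$, and show that the answer depends on the dimension. For $d=2$ the conjecture holds in every such medium. For $d\geq3$ it fails in some media, even with rates arbitrarily close to $1$: the set of $\lambda\geq 1$ admitting coexistence is always countable, but it can contain any given bounded countable set. We also determine exactly which sets are coexistence regions of graphs, answering a question of Deijfen and H\"aggstr\"om.
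\end{abstract}

\section{Introduction}\label{sect:intro}

Let $\cG$ be a connected graph of bounded degree in which each edge $e$ has a rate $r(e)\in(0,1]$. In the two-type Richardson model on $\cG$, a site is either uninfected or carries one of two infections, called $1$ and $2$. An uninfected site catches infection $1$ from a type $1$ neighbor across $e$ at rate $r(e)$, and infection $2$ from a type $2$ neighbor at rate $\lambda r(e)$. Infected sites keep their type. By symmetry we take $\lambda\geq1$. We speak of {\em infinite coexistence} when both types occupy infinitely many sites in the end. Following Deijfen and H\"aggstr\"om \cite{DH}, the {\em coexistence region} is the set of $\lambda\geq1$ for which some finite initial configuration gives this event positive probability. We denote it by $\coex(\cG)$ when $r\equiv1$, and by $\coex(r)$ when $\cG=\Z^d$.

The central problem about the model was posed by H\"aggstr\"om and Pemantle \cite{HP1,HP2}.
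\begin{conj}\label{conj}
$\coex(\Z^d)=\{1\}$ for all $d\geq2$.
\end{conj}
Coexistence at $\lambda=1$ was proved in \cite{HP1} for $d=2$, and by Garet and Marchand \cite{GM} and Hoffman \cite{Hof} for all $d$. Ahlberg, Deijfen and Hoffman \cite{ADH} settled a half-plane version of the conjecture. On the full lattice, we have the following results of H\"aggstr\"om and Pemantle \cite{HP2} and of Amir, Elboim and Kozma \cite{AEK}, respectively.
\begin{theorem}\label{thm:known}
{\rm (a)} $\coex(\Z^d)$ is countable for all $d\geq2$. {\rm (b)} $\coex(\Z^2)=\{1\}$.
\end{theorem}
The proof of (b) uses fluctuation bounds for independent passage times, a perturbation of these times, and strict convexity of the limit shape (the authors report that the last ingredient can be avoided). It leaves $d\geq3$ open.

It is hard to imagine how an exceptional value in (a) could arise. Deijfen and H\"aggstr\"om \cite{DH} constructed ladder-like graphs that have such values, and argued that removing them must involve the geometry of the lattice. Their graphs, however, are far from homogeneous and have no limit shape. One may still hope that translation invariance and a shape theorem are enough, as they essentially are for the coexistence results of \cite{GM,Hof}.

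Our aim is to decide when this is so. By a {\em medium} we mean a random family of rates on the edges of $\Z^d$ which is stationary and ergodic under translations and takes values in $[1/M,1]$ for some constant $M$. Given the medium, the dynamics is the Markov process described above. We prove the following.
\begin{itemize}
\item In every medium on $\Z^2$, almost surely $\coex(r)=\{1\}$ (Theorem \ref{thm:plane}).
\item For $d\geq3$, any $M>1$ and any countable $A\subset[1,M)$, there is a medium with values in $[1/M,1]$ such that almost surely $\coex(r)\supseteq A$ (Theorem \ref{thm:cables}).
\item In every medium on $\Z^d$, $d\geq2$, the set $\coex(r)$ is almost surely countable and contains $1$ (Theorem \ref{thm:countable}).
\end{itemize}
The first two statements are the main results, and the third is an adaptation of known arguments. Together they say that Conjecture \ref{conj} extends to all media if and only if $d=2$. On $\Z^3$ there is a medium with rates between $0.99$ and $1$ in which coexistence is possible at every rational $\lambda\in[1,1.01]$ and impossible at almost every $\lambda$. Thus the countable exceptional set in Theorem \ref{thm:known}(a) cannot be removed by any argument that applies to general media. In the plane we give such an argument. It uses neither fluctuation bounds nor regularity of the limit shape, and it contains Theorem \ref{thm:known}(b) as a special case.

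We begin, in Section \ref{sect:basic}, with general graphs. There we describe all possible coexistence regions, and so answer the question in \cite{DH} of whether every countable set occurs. Section \ref{sect:further} contains the examples on $\Z^d$. The positive results are in Sections \ref{sect:general} and \ref{sect:plane}, which can be read independently of the examples.

We end the introduction with the construction used throughout. Let the $X(e)$ be independent mean one exponential variables, independent of $r$. Type $1$ needs time $\tau(e)=X(e)/r(e)$ to cross $e$, and type $2$ needs a time $\sigma(e)$ which is exponential with rate $\lambda r(e)$. An edge is only ever used from the endpoint infected first, so we may couple $\sigma(e)$ with $\tau(e)$ as we like, independently for different edges. We always arrange that $\sigma\leq\tau$, and we take $\sigma=\tau/\lambda$ unless otherwise stated.

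Let $T(x,y)$ be the least total $\tau$-weight of a path from $x$ to $y$; minimizing paths are called geodesics. Let $t(y)$ be the time at which $y$ is infected, and let $U(y)$ be the $T$-distance to $y$ from the initial set of type $1$ sites. Then $t(y)\leq t(x)+T(x,y)$, and in particular $t\leq U$. A type $1$ site has $t(y)\geq U(y)$. Hence the {\em lead} $L(y)=U(y)-t(y)$ satisfies
\begin{equation}\label{eq:lead}
L(y)\geq0,\qquad\mbox{and $y$ has type $2$ whenever $L(y)>0$.}
\end{equation}
The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Basic examples}\label{sect:basic}

\begin{theorem}\label{thm:graphs}
A set $A\subseteq[1,\infty)$ equals $\coex(\cG)$ for some graph $\cG$ if and only if it is the union of a relatively open set and a countable set. The graph can be chosen with all degrees at most $4$.
\end{theorem}
{\bf Proof.} By \cite[Theorem 4.1]{DH}, a coexistence region contains at most countably many of its boundary points, so the condition is necessary. For the converse we interleave infinitely many of the ladders of \cite{DH}. A one-sided infinite path has empty coexistence region, so assume that $A\neq\emptyset$. Write $A$ as a countable union of intervals $[\alpha_n,\beta_n]$, possibly single points, and put
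\[
\delta_n=\frac{\beta_n-\alpha_n}{1+\alpha_n},\qquad \gamma_n=\alpha_n(1+\delta_n),\qquad\mbox{so that }\gamma_n+\delta_n=\beta_n.
\]
Let $n(1),n(2),\ldots$ take each index infinitely often.

The graph has a main spine through vertices $v_0,v_1,\ldots$, and one side spine for each index. At stage $k\geq1$, with $n=n(k)$, we add three paths. The first has $a_k$ edges and leads from $v_{k-1}$ to $v_k$. The second prolongs side spine $n$ by $\lceil\gamma_na_k\rceil$ edges to a new end $u_k$; it starts at $v_{k-1}$ if this spine has not yet been begun. The third is a bridge of $\lceil\delta_na_k+a_k^{7/8}\rceil$ edges from $u_k$ to $v_k$. Let $E_k$ be the event that the earlier stages have total weight at most $a_k^{3/4}$, and that the weight of each new path is within $a_k^{3/4}$ of its length. Choose $a_1<a_2<\cdots$ so that $\P(E_k)\geq1-2^{-k}$.

Fix $\lambda$. Suppose that the initial configuration lies in the first $k_0$ stages and that $E_k$ holds for all $k>k_0$, where $k_0$ is large. For $k>k_0$, all stages before $k$ are infected by time $a_k^{3/4}$, which is before any path of stage $k$ or later can be traversed. The types of $v_k$ and $u_k$ are therefore decided by a race between the infections at $v_{k-1}$ and at the previous end of side spine $n=n(k)$. If these agree, both $v_k$ and $u_k$ get their type. Otherwise let their speeds be $\nu$ and $\nu'$. Up to errors $O(a_k^{3/4})$, their unobstructed arrival times are
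\[
\frac{a_k}{\nu}\ \mbox{ and }\ \frac{\beta_na_k+a_k^{7/8}}{\nu'}\ \mbox{ at }v_k,\qquad
\frac{(1+\delta_n)a_k+a_k^{7/8}}{\nu}\ \mbox{ and }\ \frac{\gamma_na_k}{\nu'}\ \mbox{ at }u_k.
\]
So the main spine keeps its type if $\nu'/\nu\leq\beta_n$, and the side spine keeps its type if $\nu'/\nu\geq\alpha_n$. If $\nu'/\nu\notin[\alpha_n,\beta_n]$ and $k$ is large in terms of $n$, one type takes both $v_k$ and $u_k$.

If $\lambda\in[\alpha_n,\beta_n]$, start with type $1$ on the first $k_0$ stages, except for type $2$ at the current end of side spine $n$. With probability at least $1-2^{-k_0}$, the two types keep the main spine and side spine $n$ forever. Hence $A\subseteq\coex(\cG)$.

Now take any finite initial configuration. Almost surely $E_k$ holds for all large $k$. Since $\beta_n\geq1$, the main spine can then only be lost to a strictly faster type, so the type of $v_k$ is eventually constant. If the other type survives, it occupies an infinite self-avoiding path. This path meets only finitely many $v_k$, so it eventually follows a single side spine $n$. Thus $\lambda$ or $1/\lambda$ belongs to $[\alpha_n,\beta_n]$. In the second case $\lambda=1$, so in both cases $\lambda\in A$. \Cox

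\section{Examples in stationary media}\label{sect:further}

\begin{theorem}\label{thm:cables}
Let $d\geq3$ and $M>1$, and let $A\subset[1,M)$ be countable. There is a medium on $\Z^d$ with values in $[1/M,1]$ such that almost surely $A\subseteq\coex(r)$. For each $\lambda\in A$, coexistence is possible starting from one site of each type.
\end{theorem}
We do not claim that $\coex(r)$ has no other elements.

The idea is to lay cables in a background of rate $1$. A cable for the value $\lambda$ has a core of rate $1/\lambda$, surrounded by insulation of rate $1/M$. Type $2$ moves in the core exactly as fast as type $1$ moves outside. If the cable widens quickly enough, neither type can afford to cross the insulation. To obtain a stationary medium we let the cables merge into trees. The assumption $d\geq3$ keeps different cables apart and lets type $1$ get around the junctions. Hierarchies of fast paths were used for other counterexamples in stationary first-passage percolation by H\"aggstr\"om and Meester \cite{HM} and Alexander and Berger \cite{AB}.

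We first collect some facts about the background. Let $T_0$ be the metric given by the weights $X$. The bounds of Kesten \cite{K} and Alexander \cite{Al} imply that there is a norm $\mu_0$ with
\[
\P\left(|T_0(0,x)-\mu_0(x)|>\|x\|^{0.6}\right)\leq C\exp(-c\|x\|^{0.1}).
\]
Hence there is an $n_0$ such that, with probability at least $1/2$,
\begin{equation}\label{eq:conc}
|T_0(p,q)-\mu_0(q-p)|\leq(\|q-p\|+\sqrt n)^{0.6}
\end{equation}
for all $n\geq n_0$ and all sites $p,q\in[-n,n]^d$. (For $\|q-p\|<n^{0.1}$, use that eventually all weights in the box are below $\log^2n$.)

By Alexandrov's theorem, the convex function $\mu_0$ is twice differentiable at some $u$ with $\mu_0(u)=1$. Its derivative at $u$ is a linear functional $h$, which we call {\em height}. Let $H$ be its kernel. Choose a Euclidean norm $|\cdot|$ in which $u$ is a unit vector orthogonal to $H$, and measure distances with it in this section. Then $h(u)=1$ and
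\begin{equation}\label{eq:smooth}
\mu_0(p)\geq h(p),\qquad \mu_0(au+z)\leq a+C|z|^2/a\qquad(p\in\R^d,\ a>0,\ z\in H).
\end{equation}
We also use $h$ for the height coordinate. A {\em route} is a curve $h\mapsto hu+\zeta(h)$ starting at a large height $h_0$, where $\zeta$ is $H$-valued and $1$-Lipschitz, and $|\zeta(h)|\leq h$.

\begin{lemma}\label{lem:route}
Assume (\ref{eq:conc}). Every route is followed, within distance $O(h^{0.7})$ at height $h$, by a lattice path whose $X$-weight up to any of its sites at height $h$ is at most
\[
h-h_0+C\int_{h_0}^h|\zeta'|^2+O(h^{0.72}).
\]
\end{lemma}
{\bf Proof.} Mark points on the route at spacings of order $h^{0.7}$, and join the nearest sites by $T_0$-geodesics. By (\ref{eq:conc}), each geodesic has diameter and weight $O(h^{0.7})$, and its weight is within $O(h^{0.42})$ of the $\mu_0$-length of the step. There are $O(h^{0.3})$ steps below height $h$. Now apply (\ref{eq:smooth}) and the Cauchy--Schwarz inequality. \Cox

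\medskip\noindent
{\bf Proof of Theorem \ref{thm:cables}.} The value $\lambda=1$ is covered by the proof of Theorem \ref{thm:countable} below. Enumerate the other elements of $A$ as $\alpha_1,\alpha_2,\ldots$.

\medskip\noindent{\em The medium.} Define $\rho\in(1,2)$ by $\rho^{1+0.9(d-1)}=2$, and put $s_k=\rho^{0.9k}$ and $w_k=\rho^{0.85k}$. We form nested partitions of $\R^d$ into boxes, called cells. A cell of level $k$ will have one side of length $\ell_k\asymp\rho^k$ in direction $u$, and $d-1$ sides of length $\asymp s_k$ in $H$. Level $0$ is a uniformly shifted partition into unit cubes. To reach the next level, join the cells in pairs so as to double a side that is shortest relative to its target $\rho^k$ or $s_k$, choosing between the two pairings by a fair coin. The ratios of the sides to their targets have product $1$ and never exceed $2$, so the sides have the stated orders.

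For every label $i$ and every cell $Q$ of level $k\geq i$, choose a {\em node} uniformly in $Q+3(\ell_1+\cdots+\ell_k)u$, independently. Join it by a straight {\em segment of level $k$} to the node with label $i$ of the level $k+1$ cell containing $Q$. Along this segment the height increases by $\asymp\rho^k$, and the $H$-coordinate changes by $O(s_k)$. The segments of each label form binary trees that merge upwards.

Call a segment $I$ of level $k$ {\em clear} if, for all $j\geq k-1$, it is at distance more than $100w_{j+1}$ from every level $j$ segment with which it shares no node. Give $I$ a radius that increases linearly from $w_k$ at its lower end to $w_{k+1}$ at its upper end. The {\em tube} of $I$ is the union of the balls parallel to $H$ with centers on $I$ and these radii. Its {\em core} is defined in the same way with half the radii. From now on, only clear segments have tubes and cores. Tubes with different labels are disjoint. According to the position of the midpoint of $e$, set
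\[
r(e)=\left\{\begin{array}{ll}
1/\alpha_i&\mbox{in a core with label $i$,}\\
1/M&\mbox{in a tube but in no core,}\\
1&\mbox{elsewhere.}
\end{array}\right.
\]
This field is stationary. We will show that almost every realization has the required property. Almost every ergodic component is then a medium as in the theorem.

\medskip\noindent{\em An infinite cable.} Fix $i$ and let $\lambda=\alpha_i$. The cells containing the origin give a ray of segments $I_i,I_{i+1},\ldots$ with label $i$. We claim that almost surely $I_k$ is clear for all large $k$.

Condition on the partitions and on $I_k$. For each $j\geq k-1$, only $O(j)$ segments of level $j$ can come within $100w_{j+1}$ of $I_k$. Consider one that shares no node with $I_k$, and condition on the heights of its nodes. Their $H$-coordinates $z,z'$ have joint density $O(s_j^{-2(d-1)})$, and $z'-z$ ranges over a set of volume $O(s_j^{d-1})$. Fix $z'-z$ and project $I_k$ along the direction of the segment. This shows that the two segments can be that close only if $z$ is within $O(w_j)$ of a certain line segment of length $O(s_j)$ in $H$. The probability is therefore $O((w_j/s_j)^{d-2})$, which is $O(\rho^{-0.05j})$ because $d\geq3$. Summing over $j$ and $k$ proves the claim.

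The ray will be called the {\em axis}. Write it as $hu+z(h)$, and let $w=w(h)$ be its radius at height $h$. Then
\[
w\asymp h^{0.85},\qquad |z'|+|w'|=O(h^{-0.1}).
\]
Call the other level $k$ segment ending at the upper node of $I_k$ its {\em companion}. For large $k$, tubes of segments sharing no node with $I_k$ stay at distance at least $99w_{k+1}$ from $I_k$. Moreover, $I_k$ and its companion are more than $100w_k$ apart at their lowest common height, because $I_{k-1}$ and $I_k$ are clear.

Within distance $40w$ of the axis, a high cross-section of the tubes thus consists of the {\em main ball}, with center $z(h)$ and radius $w$, and at most one {\em companion ball}, with radius between $w/2$ and $2w$. As $h$ increases, the companion ball enters from outside, approaches $z(h)$ from a fixed direction at speed $O(h^{-0.1})$, and coincides with the main ball at the next node.

Let $h_0$ be large, put $\bar w=w(h_0)$, and let $\bar x$ be the point of the axis at height $h_0$. Start type $2$ at a site $x$ nearest to $\bar x$. Start type $1$ at all sites whose closed lattice unit cubes meet
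\[
\{p:\ h_0-\bar w\leq h(p)\leq h_0,\ \ \bar w/4\leq|p-\bar x|\leq30\bar w\}.
\]
These sites form a connected set, so the configuration can be reached with positive probability from one site of each type. We show that infinite coexistence occurs on the event (\ref{eq:conc}), which is independent of $r$. Below, $h$ and $w$ refer to the site $p$ under discussion, constants do not depend on $h_0$, and $o(\cdot)$ is uniform as $h_0\to\infty$.

\medskip\noindent{\em Upper bounds on $U$.} Let $p$ have height at least $h_0$ and lie within $11w$ of the axis point at that height. We claim that
\begin{equation}\label{eq:upper}
U(p)\leq h-h_0+\left\{\begin{array}{ll}
O(w)&\mbox{always,}\\
o(w)&\mbox{if $p$ is within $O(1)$ of a point in no tube.}
\end{array}\right.
\end{equation}
Consider the second case, and fix $\eta>0$. In the cross-section at height $h$, let $\nu$ be the unit vector pointing from $z(h)$ away from the companion ball; it is arbitrary if there is only one ball. Let $\Lambda$ be the line through $z(h)$ in direction $\nu$. Start at a point outside the balls and within $O(1)$ of $p$. Move perpendicularly away from $\Lambda$ by $5w$, which is possible since $\dim H\geq2$. Then move parallel to $\Lambda$ until level with $z(h)+5w\nu$, and then straight to that point. After its first $\eta w$ units of length are deleted, this curve keeps distance at least $c\eta^2w$ from the balls. It has length $O(w)$ and stays within $20w$ of $z(h)$.

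We now build a route downwards from height $h$. First traverse the shortened curve while descending by $h^{0.9}$. During this descent the cross-section moves by only $O(h^{0.8})=o(w)$, even if a node is passed. Next follow the position $z+5w\nu$. After each node passed, at height $h'$ say, and once the first descent is complete, rotate $\nu$ during a descent of $(h')^{0.9}$ so that it points away from the new companion. During such a rotation the two balls are within $o(w)$ of each other. Stop as soon as height $h_0$ is reached; the route is then in the initial type $1$ region.

This route keeps distance at least $c\eta^2w$ from all tubes, where $w$ is the local radius. The first descent contributes $O(w^2/h^{0.9})=O(h^{0.8})$ to $\int|\zeta'|^2$. The rotations contribute a geometric series of the same order, and $\int|z'|^2+\int|w'|^2=O(h^{0.8})$ as well. By Lemma \ref{lem:route}, a path of rate $1$ edges and weight $h-h_0+O(h^{0.8})$ leads to within $\eta w+O(1)$ of $p$. Since $T\leq MT_0$, the remaining distance costs at most $C\eta w$. As $\eta$ is arbitrary, the second bound follows. For the first, let the route end at $z(h)+5w\nu$ and use $T\leq MT_0$ from there.

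\medskip\noindent{\em Type $2$ survives.} Let $p$ be within $w/10$ of a point of the axis with height at least $h_0$. The ball of radius $w/10$ around $p$ lies in the tubes and contains no initial type $1$ site. Any path from such a site to $p$ therefore has a final part of diameter at least $cw$ on which $\tau\geq\lambda X$. Since $\tau\geq X$ everywhere, (\ref{eq:conc}) and (\ref{eq:smooth}) give
\[
U(p)\geq h-h_0-O(h^{0.6})+(\lambda-1)cw.
\]
On the other hand, Lemma \ref{lem:route} applied to the axis gives an infinite path from $x$ inside the cores, where $\sigma=X$, with weight at most $h-h_0+O(h^{0.8})$ up to height $h$. By induction along this path, each of its sites has positive lead, and hence type $2$ by (\ref{eq:lead}).

\medskip\noindent{\em Type $2$ is confined.} Let $\Omega$ consist of the points of the tubes with height above $h_0-\bar w/2$ that are within $10w$ of the axis point at their height. Suppose that type $2$ reaches a site incident to an edge whose midpoint $m$ is outside $\Omega$, and let $p$ be the first such site. The infection path from $x$ to $p$ has all its midpoints in $\Omega$, so $\sigma\geq X$ along it. The initial configuration forces $h(p)>h_0$.

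If $m$ is in no tube, the path has a final part of diameter at least $cw$ outside the cores, where $\sigma=MX/\lambda$. Then
\[
t(p)\geq h-h_0-O(h^{0.6})+(M/\lambda-1)cw,
\]
which contradicts $t\leq U$ and the second bound in (\ref{eq:upper}).

Otherwise $m$ lies in the tube of the companion of some $I_k$, at distance more than $10w$ from the axis point. The centers of the two balls at the height of $p$ are then at least $7w_k$ apart. The path entered the companion tube from the main tubes at some site $q$, at whose height the centers are at most $2w_{k+1}+O(1)\leq5w_k$ apart. Hence $h(q)\geq h+cwh^{0.1}$, and
\[
t(p)\geq T_0(x,q)\geq h-h_0+cwh^{0.1}-O(h^{0.6}).
\]
This contradicts the first bound in (\ref{eq:upper}).

So type $2$ stays within bounded distance of $\Omega$, and the infinitely many remaining sites get type $1$. \Cox

\section{A positive result in all dimensions}\label{sect:general}

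In the rest of the paper $r$ is an arbitrary medium on $\Z^d$, $d\geq2$.

\begin{theorem}\label{thm:countable}
Almost surely, $\coex(r)$ is countable and contains $1$.
\end{theorem}
The proof rests on three lemmas, all of which are used again in Section \ref{sect:plane}.

The weights $\tau$ are stationary and ergodic and have all moments. Boivin's shape theorem \cite{B} therefore gives $T(0,x)=\mu(x)+o(\|x\|)$ almost surely, where $\mu(x)=\lim_n\E T(0,nx)/n$. Since $\tau\geq X$, the function $\mu$ is a norm. Geodesics exist, and they are almost surely unique. Define
\[
D(x,y)=\limsup_{\|v\|\to\infty}\,\bigl(T(x,v)-T(y,v)\bigr).
\]

\begin{lemma}\label{lem:shape}
Almost surely, $T(p,q)$ and $D(p,q)$ both equal $\mu(q-p)+o(n)$, uniformly over sites $p,q\in[-n,n]^d$.
\end{lemma}
{\bf Proof.} Fix $\delta>0$. For large $K$, the sites $z$ such that $|T(z,q)-\mu(q-z)|\leq\delta\|q-z\|+K$ for all $q$ form a stationary set of positive density. By the ergodic theorem, every $p\in[-n,n]^d$ is within $o(n)$ of such a site $z$, and then $T(z,p)=o(n)$. The triangle inequality gives the assertion for $T$, since $\delta$ is arbitrary.

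The function $D$ is stationary and satisfies $D(x,z)\leq D(x,y)+D(y,z)$ and $|D|\leq T$. We use the averaging argument of \cite{GM,Hof}. By the reverse Fatou lemma,
\[
\E D(0,x)\geq\limsup_{n\to\infty}\bigl(\E T(0,nx)-\E T(0,(n-1)x)\bigr)\geq\mu(x).
\]
By the subadditive ergodic theorem, $D(0,nx)/n$ converges almost surely and in mean. The limit is at most $\mu(x)$ and has mean at least $\mu(x)$, so it equals $\mu(x)$. Now
\[
|D(p,q)-D(p',q')|\leq T(p,p')+T(q,q').
\]
Approximating by finitely many rational directions and using the assertion for $T$, we get $D(0,x)=\mu(x)+o(\|x\|)$. The argument of the first paragraph then applies to $D$. \Cox

\medskip\noindent
In the next two lemmas we assume that $\sigma\leq\tau/\kappa$ for some $\kappa>1$, and that the conclusion of Lemma \ref{lem:shape} holds. Put
\[
\Delta(p,q)=T(p,q)-\bigl(U(q)-U(p)\bigr),\qquad\mbox{so that }0\leq\Delta(p,q)\leq2T(p,q).
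\]

\begin{lemma}\label{lem:race}
If $\Delta(p,q)<L(p)$, then $t(q)\leq t(p)+T(p,q)/\kappa$. Equivalently,
\[
L(q)\geq L(p)-\Delta(p,q)+(1-1/\kappa)T(p,q).
\]
\end{lemma}
{\bf Proof.} Every site $v$ on the geodesic from $p$ to $q$ satisfies
\[
U(v)\geq U(q)-T(v,q)=U(p)+T(p,v)-\Delta(p,q)>t(p)+T(p,v)\geq t(v).
\]
So the whole geodesic has type $2$, and $t$ increases by at most $\sigma(e)$ along each of its edges $e$. \Cox

\medskip\noindent
The following is a version of the spiral argument of \cite{HP2}.

\begin{lemma}\label{lem:spiral}
If $\limsup_{\|y\|\to\infty}L(y)/\mu(y)>0$, then type $1$ infects only finitely many sites.
\end{lemma}
{\bf Proof.} For some $a>0$ there are sites $y$ with $R=\mu(y)$ arbitrarily large and $L(y)\geq aR$. There is a constant $\Theta$ such that $y/R$ can be joined to any point of the unit sphere of $\mu$ by a curve $z(s)$, $0\leq s\leq\Theta$, which lies on that sphere and is $1$-Lipschitz for $\mu$. Put $b=1/(\kappa-1)$ and $p(s)=Re^{bs}z(s)$. The $\mu$-length of any piece of this spiral is at most $(b+1)/b=\kappa$ times the increase of $\mu$ along it.

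Cut the spiral into $N$ pieces of length at most $aR/10$, with $N$ independent of $R$ and of the curve. Let $p_0=y,p_1,\ldots,p_N$ be sites within bounded distance of the division points. By Lemma \ref{lem:shape}, $U(p_{i+1})-U(p_i)\geq T(p_i,p_{i+1})/\kappa-o(R)$. Lemma \ref{lem:race} and induction give $L(p_i)\geq aR-o(R)$ for all $i$. For large $R$, all sites within a fixed distance of the sphere of radius $Re^{b\Theta}$ thus have type $2$, and they enclose type $1$. \Cox

\medskip\noindent
{\bf Proof of Theorem \ref{thm:countable}.} Fix an $r$ for which the conclusion of Lemma \ref{lem:shape} holds almost surely. For some site $y$, both $D(0,y)$ and $D(y,0)$ are positive with positive probability. Each of $0$ and $y$ is then the closer of the two to infinitely many sites. This is coexistence at $\lambda=1$.

Fix a finite initial configuration, and couple all values of $\lambda$ by $\sigma=\tau/\lambda$. In this standard coupling the set of type $2$ sites increases with $\lambda$ (see \cite{HP2}). Suppose that type $2$ survives at $\lambda$, and let $\lambda'>\lambda$. The infection path of a type $2$ site $y$ still has type $2$ at $\lambda'$, so $y$ is then infected by time $(\lambda/\lambda')U(y)$. By Lemma \ref{lem:spiral}, type $1$ does not survive at $\lambda'$. The coexistence events for different $\lambda$ are therefore almost surely disjoint, and only countably many of them have positive probability. There are countably many finite initial configurations. \Cox

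\section{A positive result in the plane}\label{sect:plane}

\begin{theorem}\label{thm:plane}
In every medium on $\Z^2$, almost surely $\coex(r)=\{1\}$.
\end{theorem}
In Section \ref{sect:further}, type $2$ survived without winning because it was led through more and more exceptional parts of the medium. We show that this is impossible in the plane. If type $2$ survives, it must run along an infinite dual path that avoids the geodesics from the type $1$ sources. Such a path depends on $\tau$ only. A counting argument, of the kind used for crossing geodesics by Alm and Wierman \cite{AW}, shows that it returns infinitely often to typical places. At such a place, a bounded amount of luck lets type $2$ win.

Throughout this section $d=2$. For $\eps\in(0,1/4]$, let $K(y)=K_\eps(y)$ be the least $K\geq0$ such that
\begin{equation}\label{eq:K}
|T(p,q)-\mu(q-p)|,\ \ |D(p,q)-\mu(q-p)|\ \leq\ \eps\bigl(\mu(p-y)+\mu(q-y)\bigr)+K
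\end{equation}
for all sites $p,q$. This stationary field is finite by Lemma \ref{lem:shape}. For an edge $e$, let $K(e)$ be the larger of the values at its endpoints, and let $e^*$ be the dual edge.

\begin{lemma}\label{lem:circuit}
Let $V$ satisfy $|V(p)-V(q)|\leq T(p,q)$ for all $p,q$. Let $x$ be a site and $\gamma$ a circuit such that $T(x,p)\leq V(x)-V(p)+b$ for all $p\in\gamma$. Then every site $z$ on or inside $\gamma$ satisfies
\[
V(x)-V(z)\geq D(x,z)-b.
\]
\end{lemma}
{\bf Proof.} The geodesic from $z$ to a site $v$ outside $\gamma$ meets $\gamma$ at some $p$. Hence
\[
T(x,v)-T(z,v)\leq T(x,p)-T(z,p)\leq V(x)-V(p)+b-T(z,p)\leq V(x)-V(z)+b.
\]
Let $\|v\|\to\infty$. \Cox

\medskip\noindent
For pairs of sites $e=\{x,x'\}$ and $f=\{y,y'\}$, put
\[
m(e,f)=|T(x,y)-T(x',y)-T(x,y')+T(x',y')|.
\]

\begin{lemma}\label{lem:count}
For every $K_0$ there is a constant $C$ such that, for all edges $f$ and all $n\geq1$, the sum of $m(e,f)$ over the edges $e$ within distance $n$ of $f$ that have $K(e)\leq K_0$ is at most $Cn\tau(f)$.
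\end{lemma}
{\bf Proof.} Let $f=\{y,y'\}$ and $g(x)=T(x,y)-T(x,y')$, so that $|g|\leq T(y,y')\leq\tau(f)$. Take a number $\theta$ with $|\theta|<T(y,y')$ that is not a value of $g$. Let $\Gamma_\theta$ be the set of edges between $\{g<\theta\}$ and $\{g>\theta\}$. Since $m(e,f)$ is the Lebesgue measure of $\{\theta:e\in\Gamma_\theta\}$, it suffices to show that $\Gamma_\theta$ contains at most $Cn$ of the edges in the sum.

By the triangle inequality, the geodesic to $y$ from a site of $\{g<\theta\}$ stays in that set. The same holds for $y'$ and $\{g>\theta\}$. Both sets are thus connected, so the dual of $\Gamma_\theta$ is a simple circuit or a doubly infinite simple path. It contains $f^*$.

Let $e=\{x,x'\}\in\Gamma_\theta\setminus\{f\}$, with $g(x)<\theta$. The edges $e$ and $f$, together with the geodesics from $x$ to $y$ and from $x'$ to $y'$, form a circuit $\gamma_e$. The dual curve crosses $\gamma_e$ exactly at $e$ and $f$, so an arc of it from $f^*$ to $e^*$ lies inside $\gamma_e$. Divide the edges $e$ into two classes according to the end of $f^*$ from which this arc leaves. Within a class the arcs are nested. So of any two edges in a class, one has its endpoints on or inside the circuit of the other.

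Put $V(p)=\min\{T(p,y),\,T(p,y')+\theta\}$. We have $T(x,p)=V(x)-V(p)$ on the first geodesic of $\gamma_e$, and $T(x',p)=V(x')-V(p)$ on the second. Thus Lemma \ref{lem:circuit} applies to $x$ and $\gamma_e$ with $b=2T(x,x')$. Now take two edges of the same class with $K\leq K_0$, and let $x$ and $z$ be their endpoints in $\{g<\theta\}$. By Lemma \ref{lem:circuit} and (\ref{eq:K}),
\[
\mu(z-x)/2-C\leq|V(x)-V(z)|\leq2\mu(z-x)+C.
\]
By the upper bound, the values of $V$ at the edges being counted lie in an interval of length $Cn$. By the lower bound, each unit interval accounts for a bounded number of edges. \Cox

\medskip\noindent
Fix a finite nonempty initial set of type $1$ sites, which we call {\em roots}. The geodesics from this set form a spanning forest of $\Z^2$, and the words parent, ancestor and descendant refer to this forest. Each site counts as its own ancestor and descendant. Let $B$ consist of a box containing the roots, together with all ancestors of its sites. This set is finite and connected.

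A {\em seam} is a sequence of edges $f_1,f_2,\ldots$ whose duals form a self-avoiding path, such that no $f_j$ belongs to the forest or has both endpoints in $B$. The forest and the edges within $B$ form a connected spanning graph. No dual circuit or doubly infinite dual path can avoid this graph, so at most one seam starts from each face. In particular there are countably many seams, and they are determined by $\tau$.

From the two endpoints of $f_j$, follow the ancestral lines until they meet or enter $B$, and in the latter case join them inside $B$. Together with $f_j$ this gives a circuit $\gamma_j$. The seam crosses $\gamma_j$ only at $f_j$, and it goes to infinity. Therefore
\begin{equation}\label{eq:inside}
\mbox{for $i<j$, the midpoint of $f_i$ lies inside $\gamma_j$.}
\end{equation}

\begin{prop}\label{prop:seam}
For each $\eps$, almost surely every seam satisfies $\liminf_jK_\eps(f_j)<\infty$.
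\end{prop}
{\bf Proof.} Take two directed edges $e_1=(p_1,x_1)$ and $e_2=(p_2,x_2)$. Call them a {\em fork} if $p_i$ is the parent of $x_i$ for $i=1,2$, and neither of $x_1,x_2$ is an ancestor of the other. An edge {\em belongs} to the fork if it joins a descendant of $x_1$ to a descendant of $x_2$.

We first show that for each seam there are finitely many forks such that all but finitely many $f_j$ belong to one of them. For the edges whose endpoints have different roots this is clear. For the others it suffices to show that the last common ancestors $b_j$ of the endpoints stay bounded. Suppose that $b_j\to\infty$ along a subsequence. For large $j$ in it, $\gamma_j$ consists of descendants of $b_j$, so $U\geq U(b_j)$ on $\gamma_j$. Thus $\gamma_j$ avoids a fixed box containing $B$ and $f_1$, and by (\ref{eq:inside}) it surrounds this box. Every site $v$ outside $\gamma_j$ is then a descendant of $b_j$. If $x$ is the root of $b_j$, this gives $T(x,v)=T(x,b_j)+T(b_j,v)$, and so $D(b_j,x)<0$. This contradicts Lemma \ref{lem:shape}.

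Next fix $e_1,e_2$. If they form a fork, let $N_{n,k}$ be the number of edges $f$ in $[-n,n]^2$ that belong to it and have $K(f)>k$. Otherwise put $N_{n,k}=0$. We claim that for every $\delta>0$,
\begin{equation}\label{eq:few}
\lim_{k\to\infty}\ \sup_{n\geq1}\ \P(N_{n,k}>\delta n)=0.
\end{equation}
This implies the proposition, as follows. Fix a finite family of pairs $(e_1,e_2)$. Suppose that some seam has $K(f_j)\to\infty$ and eventually belongs to forks in this family. A seam has at least $n-O(1)$ edges in $[-n,n]^2$. So for each $k$, the sum of $N_{n,k}$ over the family exceeds $n/2$ for all large $n$. By Fatou's lemma and (\ref{eq:few}), this has probability $0$. There are countably many finite families.

To prove (\ref{eq:few}), we first treat level lines at a typical level. For $\theta\in\R$, let $Z_{n,k}(\tau,\theta)$ be the number of edges $f$ in $[-n,n]^2$ with $K(f)>k$ whose endpoints can be named $y,y'$ so that
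\begin{equation}\label{eq:level}
T(x_1,y)-T(x_2,y)\ \leq\ \theta\ \leq\ T(x_1,y')-T(x_2,y').
\end{equation}
Fix a lattice path $\pi$ from $x_1$ to $x_2$. The set of $\theta$ satisfying (\ref{eq:level}) has measure $m(\{x_1,x_2\},f)\leq\sum_{e\in\pi}m(e,f)$. Let $G$ be the event that $K\leq K_0$ along $\pi$, and put
\[
F(e,f)=m(e,f)\,{\bf 1}\{K(e)\leq K_0,\ K(f)>k,\ {\rm dist}(e,f)\leq C_\pi n\},
\]
with $C_\pi$ a large constant. Let $E_0$ consist of one horizontal and one vertical edge. By translation invariance and Lemma \ref{lem:count},
\begin{align*}
\E\Bigl[{\bf 1}_G\int Z_{n,k}(\tau,\theta)\,d\theta\Bigr]
&\leq C\sum_{e\in E_0}\sum_f\E F(e,f)=C\sum_{f\in E_0}\sum_e\E F(e,f)\\
&\leq Cn\sum_{f\in E_0}\E\bigl[\tau(f);\,K(f)>k\bigr].
\end{align*}
Hence the measure of $G\cap\{Z_{n,k}>\delta n\}$ under the product of $\P$ and Lebesgue measure tends to $0$ as $k\to\infty$, uniformly in $n$.

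Now let $(\tilde\tau,\Theta)$ be any random pair whose law is absolutely continuous with respect to that product measure. Sets of small product measure have uniformly small probability under this law. Letting first $k$ and then $K_0$ tend to infinity, we obtain
\begin{equation}\label{eq:ac}
\lim_{k\to\infty}\ \sup_{n\geq1}\ \P\bigl(Z_{n,k}(\tilde\tau,\Theta)>\delta n\bigr)=0.
\end{equation}

Obtain $\tilde\tau$ from $\tau$ by adding independent mean one exponential variables $Y_1,Y_2$ to the weights of $e_1,e_2$. Let $U^\circ$ be the distance from the roots when these two edges are deleted, and put
\[
\Theta=U^\circ(p_2)+\tau(e_2)-U^\circ(p_1)-\tau(e_1).
\]
Given $r$ and the other weights, the triple $(\tilde\tau(e_1),\tilde\tau(e_2),\Theta)$ has a density. So (\ref{eq:ac}) applies.

Suppose that $e_1,e_2$ form a fork. The geodesics from the roots to $p_1$ and $p_2$ avoid both edges, so $\Theta=U(x_2)-U(x_1)$. If $y$ is a descendant of $x_1$, the geodesic from $x_1$ to $y$ avoids them too. The metric $\tilde T$ of $\tilde\tau$ therefore satisfies
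\[
\tilde T(x_1,y)=U(y)-U(x_1),\qquad \tilde T(x_2,y)\geq T(x_2,y)\geq U(y)-U(x_2).
\]
The symmetric statement holds for descendants of $x_2$. Thus every edge belonging to the fork satisfies (\ref{eq:level}) for $\tilde T$ and $\Theta$. Finally, passing from $\tau$ to $\tilde\tau$ changes $T$ and $D$, and hence $K$, by at most $Y_1+Y_2$. So $N_{n,2k}\leq Z_{n,k}(\tilde\tau,\Theta)$ unless $Y_1+Y_2>k$, and (\ref{eq:few}) follows. \Cox

\medskip\noindent
{\bf Proof of Theorem \ref{thm:plane}.} Fix an $r$ for which the conclusions of Lemma \ref{lem:shape} and Proposition \ref{prop:seam} hold almost surely, for all rational $\eps$ and all finite sets of roots. Almost every $r$ qualifies, and the condition does not involve $\lambda$. By Theorem \ref{thm:countable} it remains to exclude coexistence for $\lambda>1$.

Fix a finite initial configuration and a rational $\kappa\in(1,\lambda)$. We use the coupling
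\[
\sigma(e)=\min\{\tau(e)/\kappa,\ \tau'(e)\},
\]
where the $\tau'(e)$ are independent exponential variables with rates $(\lambda-\kappa)r(e)$, independent of $\tau$. By Lemma \ref{lem:spiral}, it suffices to show that almost surely
\begin{equation}\label{eq:goal}
\limsup_{\|y\|\to\infty}L(y)/\mu(y)>0\qquad\mbox{if type $2$ survives.}
\end{equation}

If $p$ has type $2$ and $q$ is a child of $p$, then $L(q)\geq L(p)+(1-1/\kappa)T(p,q)$. So all descendants of a type $2$ site have type $2$, and (\ref{eq:goal}) holds if some type $2$ site has infinitely many descendants. Assume from now on that type $2$ survives and that there is no such site.

\medskip\noindent{\em Type $2$ follows a seam.} Let $\cC$ be an infinite connected component of the set of type $2$ sites outside $B$. It contains all descendants of its sites. Call an edge {\em open} if it has an endpoint in $\cC$ and is not in the forest.

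Let $v\in\cC$ have a child $v'$. The edge boundary of the finite set of descendants of $v'$ consists of $\{v,v'\}$ and open edges, and its dual is a union of circuits. The two faces beside $\{v,v'\}$ are thus joined by duals of open edges. The same is trivially true for a non-forest edge at $v$. Only the edge to the parent of $v$ remains, so all four faces at $v$ are joined in this way. Since $\cC$ is connected and infinite, there is a seam $f_1,f_2,\ldots$ of open edges.

Let $y_j\in\cC$ be an endpoint of $f_j$. Then $y_j$ and $y_{j+1}$ are corners of one face, and we claim that they are joined by type $2$ sites along that face. Otherwise they are opposite corners, and the other two corners have type $1$. The ancestral lines of those two corners have type $1$. Together with a path in $B$ and the diagonal between them, they form a closed curve that no lattice path in $\cC$ meets. The segment from $y_j$ to $y_{j+1}$ crosses this curve exactly once, which is impossible because $\cC$ is connected.

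\medskip\noindent{\em The seam is nearly geodesic after a typical edge.} Put $a=(1-1/\kappa)/4$ and $\eps=a/20$. Let $y_j'$ be the other endpoint of $f_j$. The circuit $\gamma_j$ consists of ancestors of $y_j$, ancestors of $y_j'$, and sites of $B$. Lemma \ref{lem:circuit} therefore applies with $V=U$, $x=y_j$ and $b=2T(y_j,y_j')+2\max_{p,q\in B}T(p,q)$. By (\ref{eq:inside}), for $i<j$,
\[
\Delta(y_i,y_j)\leq T(y_i,y_j)-D(y_j,y_i)+b.
\]
By Proposition \ref{prop:seam} there is a least integer $K_1$ such that $K(f_l)\leq K_1$ for infinitely many $l$. For any such $l$, put $R_j=\mu(y_j-y_l)$. Then (\ref{eq:K}) gives
\begin{equation}\label{eq:defect}
\Delta(y_i,y_j)\leq8\eps\max\{R_i,R_j\}+K_2\qquad(i<j),
\end{equation}
where $K_2$ depends only on $K_1$ and on the $T$-diameter of $B$.

\medskip\noindent{\em Type $2$ gains a linear lead.} Choose $R$ large in terms of $\eps$, $K_1$ and $K_2$. Call an index $l$ with $K(f_l)\leq K_1$ {\em lucky} if the sum of $\tau'$ over the edges within $\mu$-distance $2R$ of $f_l$ is at most $1$. Given $\tau$, these events have probabilities bounded away from $0$, and they are independent for edges far apart. The seams are countably many, and they and their values of $K_1$ and $R$ are determined by $\tau$. So almost surely every seam has a lucky index. Let $l$ be one for our seam.

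For $k\geq0$, let $q_k$ be the first $y_j$ with $j>l$ and $R_j\geq2^kR$. Then $\mu(q_k-y_l)=2^kR+O(1)$. A type $2$ path joins $y_l$ to $q_0$ within distance $R+O(1)$ of $y_l$, so $t(q_0)\leq t(y_l)+1\leq U(y_l)+1$. By (\ref{eq:K}) and (\ref{eq:defect}), $U(q_0)-U(y_l)\geq R/2$. Hence $L(q_0)\geq aR$. The same two inequalities give, for all $k\geq0$,
\[
\Delta(q_k,q_{k+1})\leq18\eps2^kR<a2^kR,\qquad T(q_k,q_{k+1})\geq2^kR/2.
\]
If $L(q_k)\geq a2^kR$, then Lemma \ref{lem:race} yields
\[
L(q_{k+1})\geq(1-1/\kappa)2^kR/2=a2^{k+1}R.
\]
By induction $L(q_k)\geq a2^kR$ for all $k$. This proves (\ref{eq:goal}), and with it the theorem. \Cox

\begin{thebibliography}{99}

\bibitem{ADH} Ahlberg, D., Deijfen, M. and Hoffman, C. (2020). The two-type Richardson model in the half-plane. {\em Ann. Appl. Probab.} {\bf 30}. arXiv:1808.10796.

\bibitem{Al} Alexander, K.S. (1997). Approximation of subadditive functions and convergence rates in limiting-shape results. {\em Ann. Probab.} {\bf 25}, 30--55.

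\bibitem{AB} Alexander, K.S. and Berger, Q. (2018). Geodesics toward corners in first passage percolation. {\em J. Stat. Phys.} {\bf 172}, 1029--1056.

\bibitem{AW} Alm, S.E. and Wierman, J.C. (1999). Inequalities for means of restricted first-passage times in percolation theory. {\em Combin. Probab. Comput.} {\bf 8}, 307--315.

\bibitem{AEK} Amir, G., Elboim, D. and Kozma, G. (2026). No coexistence in the two-type Richardson model when one side is stronger than the other. arXiv:2611.30382.

\bibitem{B} Boivin, D. (1990). First passage percolation: the stationary case. {\em Probab. Theory Related Fields} {\bf 86}, 491--499.

\bibitem{DH} Deijfen, M. and H\"aggstr\"om, O. (2006). Nonmonotonic coexistence regions for the two-type Richardson model on graphs. {\em Electron. J. Probab.} {\bf 11}. arXiv:1509.06972.

\bibitem{GM} Garet, O. and Marchand, R. (2005). Coexistence in two-type first-passage percolation models. {\em Ann. Appl. Probab.} {\bf 15}, 298--330.

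\bibitem{HM} H\"aggstr\"om, O. and Meester, R. (1995). Asymptotic shapes for stationary first passage percolation. {\em Ann. Probab.} {\bf 23}, 1511--1522.

\bibitem{HP1} H\"aggstr\"om, O. and Pemantle, R. (1998). First passage percolation and a model for competing spatial growth. {\em J. Appl. Probab.} {\bf 35}, 683--692.

\bibitem{HP2} H\"aggstr\"om, O. and Pemantle, R. (2000). Absence of mutual unbounded growth for almost all parameter values in the two-type Richardson model. {\em Stochastic Process. Appl.} {\bf 90}, 207--222.

\bibitem{Hof} Hoffman, C. (2005). Coexistence for Richardson type competing spatial growth models. {\em Ann. Appl. Probab.} {\bf 15}, 739--747.

\bibitem{K} Kesten, H. (1993). On the speed of convergence in first-passage percolation. {\em Ann. Appl. Probab.} {\bf 3}, 296--338.

\end{thebibliography}

\end{document}
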